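# The Rényi Centers of the Amplitude Constrained Gaussian Channel: A Four-Thirds Law

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider the Gaussian channel with unit noise variance and inputs in $[-A,A]$. Its Rényi center of any finite positive order $\alpha$ is the Rényi mean of a unique prior, and this prior has finitely many mass points. Their number is proved to be
$$(1+o(1))\,\frac{3}{4\pi}\Big(\frac{3\pi}{2}\Big)^{1/3}\alpha^{2/3}A^{4/3}\qquad\text{as }A\to\infty,$$
and their limiting distribution is determined. For $\alpha=1$ this gives the growth of the support of the capacity achieving input distribution, a question going back to Smith's work of 1971. The best bounds previously known to us are of orders $A\sqrt{\ln A}$ and $A^2$. The number of mass points is also shown to be nondecreasing in $A$ and to grow one point at a time, always at the origin.

## I. Introduction

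Nakiboğlu [1, Thm. 1] proved that the Rényi capacity of any set of probability measures equals its Rényi radius, and that a set with finite capacity has a unique Rényi center. For finite orders the center has no closed form. It can be identified when the set has enough symmetry: for the shifts of a density around a circle, it is the uniform distribution [1, Example 5]. When the shifts are confined to an interval, even the size of the prior that produces the center is hard to determine.

We answer this question for the Gaussian density. Let $\phi$ be the standard normal density. For a probability measure $P$ on $[-A,A]$, Sibson's order $\alpha$ Rényi information [2] is
$$I_\alpha(P)=\frac{\alpha}{\alpha-1}\ln\int\Big(\int\phi(y-x)^\alpha P(dx)\Big)^{1/\alpha}dy, \tag{1}$$
and $I_1(P)$ is the mutual information. The Rényi mean of $P$ is the density proportional to the integrand of the outer integral. For each $\alpha\in(0,\infty)$, $I_\alpha$ has a unique maximizer, which has finite support (Lemma 3). Its Rényi mean is the Rényi center by [1, Thm. 1].

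We denote the number of mass points of the maximizer by $K_\alpha(A)$. Thus $K_1(A)$ is the number of input levels needed to attain the Shannon capacity, and $K_{1/(1+\rho)}(A)$ is the number needed to maximize Gallager's function $E_0(\rho,\cdot)$ [3].

### A. The Number of Mass Points

Smith [4] proved that $K_1(A)$ is finite, by an analyticity argument that gives no bound. Dytso, Yagli, Poor, and Shamai [5] used Karlin's oscillation theorem to prove $K_1(A)=O(A^2)$, and they gave a lower bound of order $A$. Wang, Barletta, and Dytso [6] raised the lower bound to order $A\sqrt{\ln A}$, which rules out linear growth. We know of no better bounds.

Mattingly, Transtrum, Abbott, and Machta [7] observed the exponent $4/3$ numerically. Abbott and Machta [8] then obtained it from a nonrigorous continuum approximation, in which the prior is a comb with slowly varying spacing.

Computations also suggest that mass points are added one at a time, at the origin, as $A$ grows; see Sharma and Shamai [9]. We know of no earlier proof that $K_1$ is monotone.

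### B. Zeros, Nodes, and Barriers

The following heuristic explains the answer for $\alpha=1$. The optimality conditions involve the prior smoothed twice by $\phi$. Consider a comb with local spacing $2\pi/\xi(x)$. Two smoothings leave a ripple of size $e^{-\xi^2}$, whose phase lags behind the comb by $2\xi^2\xi'$. Optimality puts the mass points at the troughs of this ripple, so the lag should be an odd multiple of $\pi$. A lag of $\pi$ gives $\xi=(3\pi d/2)^{1/3}$ at distance $d$ from the left endpoint. Integrating $\xi/2\pi$ gives the constant in the abstract.

The proof does not assume that the optimal prior resembles a comb. Instead we show that any $2J$ prescribed zeros of the smoothed function determine a measure with $J$ atoms, and that these atoms increase with the zeros. This comparison principle lets us slide explicit combs against the optimal prior until they touch.

Several ingredients come from earlier work. Zero counting for this channel is due to [5]. Our correspondence between zeros and atoms is a nonlinear analogue of Gaussian quadrature for Chebyshev systems [10], [11]. Slowly varying combs appear in [8]. The touching argument is modeled on the sliding method for elliptic equations [12].

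### C. Main Contributions

1. Theorem 1 determines $K_\alpha(A)$ asymptotically, including the constant, for every $\alpha\in(0,\infty)$. It also shows that the mass points, divided by $A$, have the limiting density $\frac23(1-|s|)^{1/3}$ on $[-1,1]$.
2. Theorem 2 shows that $K_\alpha(A)$ takes the values $2,3,4,\dots$ in succession, and that every transition takes place at the origin.

### D. Notational Conventions

The order $\alpha$ is fixed throughout, and constants may depend on it. We put $p=1/\alpha$ and $B=\sqrt\alpha\,A$. The centered normal density of variance $T$ is $\phi_T$, and $\lambda_{a,w}=w\sum_{j\in\mathbb Z}\delta_{ja}$. *Symmetric* means invariant under $x\mapsto-x$.

Zeros are real and are counted with multiplicity. An entire function $F$ *vanishes on* $z=(z_1,\dots,z_n)$ if $F(x)/\prod_i(x-z_i)$ is entire. Inequalities between vectors are coordinatewise. For a nondecreasing list $y=(y_1,\dots,y_n)$ we write
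$$Z(y)=(y_1,y_2,y_2,\dots,y_{n-1},y_{n-1},y_n)\in\mathbb R^{2n-2}.$$
The sorted list obtained by inserting one more entry $0$ into $y$ is $y^\circ$.

## II. Preliminaries

### A. A Nonlinear Smoothing Operator

Let $\Psi(t)=(t^{p-1}-1)/(p-1)$ for $t>0$, with $\Psi=\ln$ if $p=1$. This function is strictly increasing, and
$$\Psi(1+g)=g+\tfrac{p-2}{2}g^2+O(|g|^3)\qquad(g\to0). \tag{2}$$
Call a nonzero positive measure *admissible* if the masses it gives to unit intervals are bounded. For admissible $\mu$ define
$$\mathcal N\mu=\phi*\Psi(\phi*\mu).$$

**Lemma 1.** Let $\mu$ be admissible.

(a) $\mathcal N\mu$ is entire. The operator $\mathcal N$ preserves order, commutes with translations and reflections, and maps Lebesgue measure to zero.

(b) If $\mu_n\to\mu$ vaguely, with a common bound on the masses of unit intervals, then $\mathcal N\mu_n\to\mathcal N\mu$ locally uniformly on $\mathbb C$.

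(c) If $\mu$ has compact support, then $\mathcal N\mu(x)<0$ for large $|x|$. On any given compact set, $\mathcal N(w\delta_0)>0$ for large $w$. For any given $w$, $\mathcal N\lambda_{a,w}(a/2)<0$ for large $a$.

(d) For each $C$ there is a $C'$ with the following property. Suppose that $\mu$ and $\tilde\mu$ give mass at most $C$ to unit intervals, agree on $[a,\infty)$, and give mass at least $1/C$ to every interval of length $C$ in $[a,\infty)$. Then
$$|\mathcal N\mu(x)-\mathcal N\tilde\mu(x)|\le C'e^{-(x-a)^2/4}\qquad(x\ge a).$$

*Proof.* The function $f=\phi*\mu$ is bounded, and $f(y)\ge c\exp(-y^2/2-|y|/c)$ for some $c>0$. Hence
$$|\Psi(f(y))|\le C_1e^{ry^2/2},\qquad r=\max\{1-p/2,\,1/2\}<1. \tag{3}$$
The constant $C_1$ depends only on the bound for unit intervals and on a lower bound for the mass of a fixed compact set. Dominated convergence gives (a) and (b). The first and last claims of (c) follow from Fatou's lemma, because $\Psi(0+)<0$. The middle claim follows from monotone convergence and compactness.

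For (d), take $a=0$ and put $\tilde f=\phi*\tilde\mu$. For $y\ge0$, both $f(y)$ and $\tilde f(y)$ lie in a fixed compact subset of $(0,\infty)$, and they differ by $O(e^{-y^2/2})$. This range contributes $O(e^{-x^2/4})$. For $y\le0$, use (3) and $\phi(x-y)\le\phi(y)e^{-x^2/2}$. ∎

By part (c) we may fix $a_*,w_*>0$ such that
$$\mathcal N(w_*\delta_0)(0)>0>\mathcal N\lambda_{a_*,w_*}(a_*/2). \tag{4}$$

### B. Sign Changes

A signed measure has *at most $S$ sign changes* if the line can be divided into $S+1$ consecutive intervals, possibly single points, on which it is alternately nonnegative and nonpositive. The sign assigned to the rightmost interval is its *last sign*. Part (a) of the next lemma is the classical rule of signs [10].

**Lemma 2.** (a) Let $\tau\ne0$ have at most $S$ sign changes, and let $\phi*|\tau|$ be finite everywhere. Then $\phi*\tau$ has at most $S$ zeros. If it has exactly $S$, then for large $x$ its sign is the last sign of $\tau$.

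(b) If $\mu\neq\tilde\mu$ are admissible and $\tau=\mu-\tilde\mu$ has at most $S$ sign changes, then the same conclusions hold for $\mathcal N\mu-\mathcal N\tilde\mu$.

*Proof.* The case $S=0$ of (a) is clear. Otherwise let $c$ separate the first two intervals. The measure $(y-c)\tau(dy)$ has at most $S-1$ sign changes and the same last sign. If it is zero, then $\phi*\tau$ has no zeros. If not, apply induction and Rolle's theorem to
$$\frac{d}{dx}\Big[e^{x^2/2-cx}\,\phi*\tau\Big]=e^{x^2/2-cx}\,\phi*\big((y-c)\tau\big).$$
When the bracket has $S$ zeros, its derivative has none to the right of the last of them, so the two have the same sign there.

For (b), apply (a) twice, noting that $\Psi(\phi*\mu)-\Psi(\phi*\tilde\mu)$ has the sign of $\phi*\tau$. ∎

Taking $\tilde\mu$ to be Lebesgue measure gives the following.
$$\text{If $\mu$ consists of $J$ atoms, then $\mathcal N\mu$ has at most $2J$ zeros.} \tag{5}$$

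### C. The Optimal Prior

**Lemma 3.** For $A>0$, $I_\alpha$ has a unique maximizer, which is symmetric and finitely supported. Let $x=(x_1,\dots,x_K)$ be the increasing list of its mass points multiplied by $\sqrt\alpha$. Then $x_1=-B$ and $x_K=B$. There is a symmetric measure $\mu_B$ with these atoms such that $u_B=\mathcal N\mu_B$ is nonnegative on $[-B,B]$ and vanishes on $Z(x)$. The measure $\mu_B$ is weakly continuous in $B$, and it converges to a positive multiple of $\delta_0$ as $B\downarrow0$.

*Proof.* Let $P'$ be the image of $P$ under multiplication by $\sqrt\alpha$, and let $f=\phi*P'$. A change of variables in (1) gives $I_\alpha(P)=h_p(f)-h_p(\phi)$. Here $h_p(f)=\frac1{1-p}\ln\int f^p$, and $h_1$ is the differential entropy. So we must minimize $\int f\Psi(f)$ over priors $P'$ on $[-B,B]$.

This functional is weakly continuous. It is strictly convex, because $t\Psi(t)$ is strictly convex and convolution with $\phi$ is injective. Compactness therefore gives a unique minimizer, which is symmetric and continuous in $B$.

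Differentiate in the direction of $\delta_s$; the bound (3) justifies this. Since $(t\Psi(t))'=p\Psi(t)+1$, we get
$$\phi*\Psi(f)(s)\ge\int f\Psi(f)=\Psi(\kappa)\qquad(|s|\le B),$$
where $\kappa=e^{-h_p(f)}$. Integration against $P'$ shows that equality holds on its support. Put $\mu_B=P'/\kappa$. The identity $\Psi(t/\kappa)=\kappa^{1-p}(\Psi(t)-\Psi(\kappa))$ shows that $u_B\ge0$ on $[-B,B]$, with equality on the support.

By Lemma 1, $u_B$ is entire and is negative far away. Thus the support is finite, and interior atoms are zeros of multiplicity at least two. If $\pm B$ were not atoms, then by (5) the zeros of $u_B$ would be exactly $K$ double zeros. This would give $u_B\le0$ everywhere, which is impossible for a nonzero entire function that is nonnegative on $[-B,B]$. ∎

## III. A Comparison Principle

### A. The Nodes as Functions of the Zeros

**Lemma 4.** Let $z\in\mathbb R^{2J}$.

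(a) There is a unique measure $\nu_z$ consisting of $J$ atoms such that $\mathcal N\nu_z$ vanishes on $z$. Moreover $\mathcal N\nu_z=-R\prod_i(\cdot-z_i)$, where $R>0$ on the real line.

(b) Let $G_1(z)<\dots<G_J(z)$ be its atoms, called the *nodes* of $z$. Each $G_j$ is nondecreasing in each coordinate of $z$, and $G_j(z+d\mathbf 1)=G_j(z)+d$.

*Proof.* Call $z$ *solvable* if such a measure exists. The factorization follows from (5) and Lemma 1(c). The difference of two measures with $J$ atoms has at most $2J-1$ sign changes. Hence Lemma 2 gives uniqueness, and with it the translation rule.

(i) *Monotonicity.* Let $z$ and $\tilde z$ be solvable and differ in one coordinate, which is $s$ in $z$ and $\tilde s>s$ in $\tilde z$. Let $Q$ be the monic polynomial whose roots are the other $2J-1$ coordinates. Then
$$\mathcal N\nu_{\tilde z}-\mathcal N\nu_z=Q(y)\big[(y-s)R(y)-(y-\tilde s)\tilde R(y)\big].$$
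The bracket is positive at $s$, and it has no zeros by Lemma 2. So $\nu_{\tilde z}-\nu_z$ has exactly $2J-1$ sign changes, with last sign positive. This forces $G_1(z)<G_1(\tilde z)<\dots<G_J(z)<G_J(\tilde z)$.

(ii) *The solvable set is open.* Vanishing on $z$ means that the $2J$ divided differences of $\mathcal N\nu$ at $(z_1),(z_1,z_2),\dots,(z_1,\dots,z_{2J})$ are zero. These are continuously differentiable in $z$, the atoms, and the masses. A nonzero vector in the kernel of the Jacobian with respect to the atoms and masses would give a nonzero function
$$h(y)=\sum_j(a_j+b_jy)\,\phi(y-G_j(z))$$
such that $\phi*\big(\Psi'(\phi*\nu_z)\,h\big)$ vanishes on $z$. By Rolle's theorem, a nonzero sum of $J$ exponentials with linear coefficients has at most $2J-1$ zeros. The same is thus true of $h$, contradicting Lemma 2(a). The implicit function theorem applies.

(iii) *Every $z$ is solvable.* By (4) and Lemma 1, $J$ consecutive atoms of $\lambda_{a_*,w_*}$ form a measure whose image under $\mathcal N$ has $2J$ zeros. So some $z$ is solvable. By (i), (ii), and the translation rule, the nodes are locally 1-Lipschitz for the supremum norm. They therefore stay bounded along any bounded half-open segment of solvable points.

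The masses stay bounded too, for otherwise Lemma 1(c) would make $\mathcal N\nu_z$ positive at $z_1$. The total mass stays away from zero, because $\phi*\nu_z<1$ would imply $\mathcal N\nu_z<0$ everywhere. A subsequence thus converges to a nonzero measure with at most $J$ atoms. By Lemma 1(b), its image vanishes on the endpoint of the segment, and by (5) it has exactly $J$ atoms. So solvability propagates along every segment. ∎

**Lemma 5.** Let $\hat\mu$ be an admissible measure consisting of atoms $\hat x_1<\hat x_2<\cdots$, more than $J$ in number and with no finite accumulation point. Suppose that $\mathcal N\hat\mu$ vanishes on $\hat z\in\mathbb R^{2J}$. If $z\ge\hat z$, then $G_j(z)>\hat x_j$ for all $j\le J$.

*Proof.* By Lemma 4(b) we may take $z=\hat z$. By Lemma 2, $\nu_z-\hat\mu$ has at least $2J$ sign changes. It has at most $J$ positive atoms. Its signs therefore contain the pattern $-,+,-,\dots,+,-$, in which all $J$ nodes occur as plus signs. ∎

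### B. Symmetric Configurations

**Lemma 6.** Let $\nu\ne\tilde\nu$ be symmetric measures with $J$ atoms each, located at $y_1<\dots<y_J$ and $\tilde y_1<\dots<\tilde y_J$. Suppose that $\mathcal N\tilde\nu-\mathcal N\nu=QD$, where $Q$ is monic with $2J-2$ roots, all real, and $D$ is entire and nonnegative at some real point. Then $\tilde y_j<y_j$ for $j\le J/2$.

*Proof.* By symmetry $\tilde\nu-\nu$ has an even number of sign changes, hence at most $2J-2$. By Lemma 2, $D$ has no zeros, so it is positive. There are then exactly $2J-2$ sign changes, and the first and last signs are positive. Consequently each open interval $(\tilde y_i,\tilde y_{i+1})$ contains an atom of $\nu$.

Suppose that $y_j\le\tilde y_j$ for some $j\le J/2$. Then $\nu$ has at least $j$ atoms in each of $(-\infty,\tilde y_j]$ and $[\tilde y_{J+1-j},\infty)$. It has at least $J+1-2j$ atoms between these two sets. This makes $J+1$ atoms, a contradiction. ∎

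**Lemma 7.** (a) If $z,\tilde z\in\mathbb R^{2J}$ are sorted and symmetric, and $|z_i|\le|\tilde z_i|$ for all $i$, then $G_j(\tilde z)\le G_j(z)$ for $j\le J/2$.

(b) The list $x$ of Lemma 3 satisfies
$$x_j<G_j(Z(x))<x_{j+1}\qquad(1\le j<K), \tag{6}$$
$$G_j(Z(x^\circ))\le x_j\qquad(1\le j\le K/2). \tag{7}$$

*Proof.* (a) Symmetric $z$ have symmetric $\nu_z$, by uniqueness. Move one pair $\pm s$ at a time, to $\pm\tilde s$ with $\tilde s>s\ge0$. Lemma 6 applies with $D(y)=(y^2-s^2)R(y)-(y^2-\tilde s^2)\tilde R(y)$, which is positive at $s$.

(b) Lemma 5 with $\hat\mu=\mu_B$, together with its mirror image, gives (6).

For (7), let $Q(y)=(y^2-B^2)\prod_{1<j<K}(y-x_j)^2$ and write $u_B=QR_0$. On $[-B,B]$ we have $Q\le0\le u_B$, so $R_0(0)\le0$. The measure $\tilde\nu=\nu_{Z(x^\circ)}$ has $K$ atoms, and $\mathcal N\tilde\nu=-y^2QR$. If $\tilde\nu=\mu_B$, then (7) holds with equality. Otherwise apply Lemma 6 with $D=-y^2R-R_0$, which is nonnegative at $0$. ∎

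## IV. The Mass Points

**Theorem 1.** For every $\alpha\in(0,\infty)$,
$$\lim_{A\to\infty}\frac{K_\alpha(A)}{A^{4/3}}=\frac3{4\pi}\Big(\frac{3\pi}2\Big)^{1/3}\alpha^{2/3}\approx0.400\,\alpha^{2/3}.$$
For each $s\in[0,1]$, the fraction of the mass points that lie in $[-A,-A+sA]$ tends to $s^{4/3}/2$.

**Theorem 2.** For every $\alpha\in(0,\infty)$ there are amplitudes $0=A_1<A_2<\cdots$, tending to infinity, such that $K_\alpha(A)=k$ for $A_{k-1}<A\le A_k$. For $k\ge2$, as $A\downarrow A_k$, the list of mass points converges to the list at $A_k$ with one entry $0$ inserted.

Thus at $A_k$ a new mass point appears at the origin if $k$ is even, and the central mass point splits in two if $k$ is odd.

### A. Barriers

A *barrier* consists of an admissible measure $\hat\mu$, made of atoms $\hat x_1<\hat x_2<\cdots$ tending to infinity, and a sequence of zeros $\hat z_1<\hat z_2<\cdots$ of $\mathcal N\hat\mu$. We write $t_j=\hat z_{2j-1}$. The next lemma restricts the places where a barrier can touch the optimal list $x$.

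**Lemma 8.** (a) If $j\ge2$ minimizes $x_i-t_i$ over $1\le i\le K$, then $t_j>\hat x_{j-1}$.

(b) If $j\le K/2$ minimizes $x_i^\circ-t_i$ over $1\le i\le K+1$, then $t_j>\hat x_j$.

*Proof.* In (a), let $d=x_j-t_j$. Since $\hat z_{2i-2}<\hat z_{2i-1}=t_i$, every coordinate of $Z(x)$ is at least the corresponding coordinate of $\hat z+d\mathbf 1$. By (6) and Lemma 5, applied to the translated barrier,
$$t_j+d=x_j>G_{j-1}(Z(x))>\hat x_{j-1}+d.$$
In (b) we have $x_j^\circ=x_j$. The same argument with (7) gives $t_j+d=x_j\ge G_j(Z(x^\circ))>\hat x_j+d$. ∎

A *profile* is a function $H(s)=\sum_{k=0}^mc_k(s-s_k)_+$, with $m\ge1$ and $0=s_0<\dots<s_m$, that is positive for all $s>0$. We associate with it the increasing bijection of $[0,\infty)$ given by
$$\Theta(s)=\frac1{2\pi}\int_0^s\big(\tfrac32H(v)\big)^{1/3}dv.$$

**Lemma 9.** For each profile there are barriers, indexed by large real numbers $L$, with the following properties for all fixed $C,\eta>0$ as $L\to\infty$.

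(a) $t_j=L\,\Theta^{-1}(jL^{-4/3})+o(L)$, uniformly for $1\le j\le CL^{4/3}$.

(b) If $c_0<\pi$, then for large $L$ we have $t_j<\hat x_j$ whenever $t_j\le(s_1-\eta)L$.

(c) If the slope of $H$ on $(s_k,s_{k+1})$ is less than $-\pi$, then for large $L$ we have $t_j<\hat x_{j-1}$ whenever $s_k+\eta\le t_j/L\le s_{k+1}-\eta$.

Lemma 9 is proved in §V.

### B. The Growth Law

*Proof of Theorem 1.* Put
$$c(\gamma)=\frac3{8\pi}\Big(\frac{3\gamma}2\Big)^{1/3},\qquad n(s)=\#\{j:x_j\le-B+sB\}.$$
If $H(v)=\gamma v$ on $[0,s]$, then $\Theta(s)=c(\gamma)s^{4/3}$. By symmetry it suffices to prove that $n(s)/B^{4/3}\to c(\pi)s^{4/3}$ for $0<s\le1$.

(i) *The upper bound on $K$.* We may restrict attention to a sequence of amplitudes along which $K\to\infty$. Fix $\gamma>\pi$ and $0<\eta<1/4$. Let $H$ be the profile that

- rises linearly to $\gamma\eta^3$ on $[0,1]$ and stays constant until $a-\eta$;
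- rises linearly to $\gamma$ on $[a-\eta,a]$;
- falls with slope $-\gamma$ on $[a,a+1-\eta]$ and is constant afterwards.

Put $b=a+1-2\eta$, and choose $a$ so that $\Theta(b-2)=c(\gamma)(1+4\eta)$. This is possible with $b-2>1$, since $\Theta(1)=c(\gamma)\eta$. Adding the contributions of the plateau, the rise, and the descent gives
$$\Theta(b)-\Theta(b-2)\le c(\gamma)\big[\tfrac43\eta(1+\eta)+\tfrac43\eta+1\big]\le c(\gamma)(1+3\eta).$$
Hence $\Theta(b)\le c(\gamma)(2+7\eta)$ and $\Theta(b-2)>\Theta(b)/2$.

Define $L$ by $K=\Theta(b)L^{4/3}$, and take the barrier of Lemma 9. Then $t_K=(b+o(1))L$. Let $j$ minimize $x_i-t_i$. Lemmas 8(a) and 9(c) give $t_j\le(a+o(1))L$. By minimality,
$$B-x_j\ge t_K-t_j\ge(1-2\eta-o(1))L. \tag{8}$$
If $B<L$, then $t_K-t_j\le2B<2L$. In that case Lemma 9(a) gives $j\ge(\Theta(b-2)-o(1))L^{4/3}>K/2$, so $x_j\ge0$. Thus $B\ge(1-2\eta-o(1))L$, either trivially or by (8). Letting $\eta\downarrow0$ and $\gamma\downarrow\pi$ yields
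$$\limsup_{B\to\infty}K/B^{4/3}\le2c(\pi). \tag{9}$$

(ii) *A second family of barriers.* Fix $0<\gamma<\pi$ and $s_1,\eta>0$. Let $H(s)=\gamma s+c_1(s-s_1)_+$, with $c_1$ so large that $\Theta(s_1+\eta)>3c(\pi)$, and take $L=B$. By (9) and Lemma 9(a), $t_{K+1}\le(s_1+\eta)B$ for large $B$.

Let $j$ minimize $x_i^\circ-t_i$. Then
$$x_j^\circ-x_i^\circ\le(s_1+\eta)B-t_i\qquad(1\le i\le K+1). \tag{10}$$
Lemmas 8(b) and 9(a,b) show that
$$j>K/2\quad\text{or}\quad j\ge\big(c(\gamma)s_1^{4/3}-o(1)\big)B^{4/3}. \tag{11}$$

(iii) *The lower bound on $n(s)$.* Take $s_1+2\eta\le1$. Since $t_1=o(B)$, (10) with $i=1$ gives $x_j^\circ<-B+(s_1+2\eta)B\le0$ for large $B$. So $j\le K/2$, and (11) gives
$$n(s_1+2\eta)\ge j\ge\big(c(\gamma)s_1^{4/3}-o(1)\big)B^{4/3}.$$
Letting $\eta\downarrow0$ and $\gamma\uparrow\pi$, we obtain $\liminf n(s)/B^{4/3}\ge c(\pi)s^{4/3}$ for $0<s\le1$.

(iv) *The upper bound on $n(s)$.* For $s=1$ this is (9). For $s<1$, take $0<\eta<1-s$ and $s_1=1+\eta$. Take $\gamma<\pi$ so close to $\pi$ that $c(\gamma)s_1^{4/3}>c(\pi)$. By (9), both alternatives in (11) give $j>K/2$ for large $B$, so $x_j^\circ\ge0$. Apply (10) with $i=n(s)$, for which $x_i^\circ=x_i\le-B+sB$. This gives $t_i\le(s+2\eta)B$. By Lemma 9(a),
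$$\limsup n(s)/B^{4/3}\le c(\pi)(s+2\eta)^{4/3}.$$
Now let $\eta\downarrow0$. ∎

### C. The Transitions

*Proof of Theorem 2.* (i) *Monotonicity.* Suppose that $B<B'$, but that the corresponding optimal lists $x$ and $x'$ have sizes $K>K'$. Let $\tilde x$ be $x'$ with $K-K'$ zeros inserted. We claim that
$$G_j(Z(\tilde x))\le x'_j\qquad(j\le K'/2). \tag{12}$$
For one inserted zero this is (7). Each further insertion adds two coordinates to the vector of zeros, and lowers the $j$th node by Lemma 5.

Let $d=\max_{i\le K/2}(x_i-\tilde x_i)$, so that $d\ge B'-B>0$. Let $j$ attain the maximum. Then $\tilde x_j<x_j<0$. Hence $j\le K'/2\le(K-1)/2$ and $\tilde x_j=x'_j$.

Form a list $y$ from $x$ by moving the negative entries left by $d$ and the positive entries right by $d$. Then $|y_i|\ge|\tilde x_i|$ and $y_i\ge x_i-d$ for all $i$. Lemma 7(a), Lemma 4(b), and (6) give
$$G_j(Z(\tilde x))\ge G_j(Z(y))\ge G_j(Z(x))-d>x_j-d=x'_j.$$
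This contradicts (12).

(ii) *The jumps.* Weak continuity of $\mu_B$ makes $K$ lower semicontinuous in $B$. Being nondecreasing, it is left continuous.

Fix $B_0\ge0$, with optimal list $x$ of size $K_0$, where $K_0=1$ if $B_0=0$. By Lemmas 1(b) and 3, $u_B\to u_{B_0}$ locally uniformly on $\mathbb C$ as $B\to B_0$. The function $u_B$ has at least $2K-2$ zeros in $[-B,B]$, whereas $u_{B_0}$ has at most $2K_0$ zeros. Hence $K\le K_0+1$ for $B$ near $B_0$. In particular $K=2$ for small $B$. Together with Theorem 1, this gives the amplitudes $A_k$.

Suppose that a jump occurs at $B_0>0$. Then $u_{B_0}$ has exactly $2K_0$ zeros, all in $[-B_0,B_0]$. By symmetry,
$$u_{B_0}(y)=-(y^2-s^2)\,Q(y)R(y),$$
where $s\ge0$, $R>0$, and $Q$ is the polynomial from the proof of Lemma 7(b). Nonnegativity on $[-B_0,B_0]$ forces $s=0$. As $B\downarrow B_0$, the $2K_0$ zeros supplied by the mass points must therefore converge to $Z(x^\circ)$. ∎

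## V. Construction of the Barriers

### A. Slowly Modulated Combs

**Lemma 10.** Fix $M>0$ and $\beta\in\mathbb R$. Let $\xi$ be a smooth positive function on $\mathbb R$, let $\theta'=\xi$, and put $\sigma=2\xi^2\xi'$. Assume that, for every real $x$, $\sigma$ extends holomorphically to the disc of radius $\xi(x)^2$ about $x$ and is bounded by $M$ there. Define
$$\nu=\sum_{x:\ \theta(x)\in2\pi\mathbb Z}\frac{2\pi}{\xi(x)}\big(1+\beta e^{-\xi(x)^2}\big)\delta_x.$$
If $\inf\xi$ is large enough, then $\nu$ gives mass between $1/2$ and $2$ to every unit interval, $\theta-\sigma$ is strictly increasing, and
$$e^{\xi(x)^2}\mathcal N\nu(x)=2\cos\big(\theta(x)-\sigma(x)\big)+\beta+p-2+O\big(1/\xi(x)\big). \tag{13}$$
The threshold and the implied constant depend only on $M$, $\beta$, and $p$.

*Proof.* By translation it suffices to work at $x=0$. Put $k=\xi(0)$, $\sigma_0=\sigma(0)$, and $\epsilon=e^{-k^2/2}$.

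Since $\xi^3=k^3+\frac32\int_0^z\sigma$, the function $\xi$ is holomorphic on $|z|<k^2$, with $\xi'=O(k^{-2})$. On the disc of half the radius, Cauchy's estimate gives $\xi''=O(k^{-4})$ and $\sigma'=O(k^{-2})$. The first two assertions follow. For $|z|\le11k$ we also obtain
$$\theta(z)=\theta(0)+kz+\frac{\sigma_0z^2}{4k^2}+O(k^{-1}),\qquad\xi(z)^2=k^2+O(|z|/k). \tag{14}$$
In this region $\operatorname{Re}\xi>0$, so $\operatorname{Im}\theta(z)$ has the sign of $\operatorname{Im}z$.

Choose real points $a_\pm$ within distance $1$ of $\pm10k$ such that $\theta(a_\pm)\in\pi+2\pi\mathbb Z$. Let $\Gamma_T$ be the path that goes from $a_-$ up to height $Tk$, then across, then down to $a_+$. In what follows $y$ is real and $|y|\le3k$.

(i) *The first harmonic.* For $T\in\{1,2\}$ let $E_T=\phi_T*e^{i\theta}$. In this integral, replace $[a_-,a_+]$ by $\Gamma_T$. The real tails and the vertical sides contribute $O(\epsilon^3)$, because there $|\operatorname{Re}z-y|\ge6k$ and $|e^{i\theta}|\le1$. On the horizontal side write $z=y+v+iTk$. Then
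$$\phi_T(z-y)e^{ik(z-y)}=\epsilon^T\phi_T(v),\qquad\frac{\sigma_0z^2}{4k^2}=-\frac{T^2\sigma_0}4+O\Big(\frac{|y|+|v|}k\Big).$$
Therefore (14) gives
$$E_T(y)=\epsilon^Te^{i(\theta(0)+ky-T^2\sigma_0/4)}\Big[1+O\Big(\frac{1+|y|}k\Big)\Big]. \tag{15}$$

(ii) *One smoothing.* Let $F(z)=\phi(y-z)(1+\beta e^{-\xi(z)^2})$. Apply the residue theorem to $F(z)\cot(\theta(z)/2)$ on the rectangle formed by $\Gamma_1$ and its conjugate. This gives the Abel–Plana formula
$$\sum_{\substack{a_-<x<a_+\\ \theta(x)\in2\pi\mathbb Z}}\frac{2\pi F(x)}{\xi(x)}=\int_{a_-}^{a_+}F+2\operatorname{Re}\int_{\Gamma_1}\frac{F\,e^{i\theta}}{1-e^{i\theta}}\,dz.$$
On the vertical sides, $e^{i\theta(a_\pm+iv)}=-\exp(-\xi(a_\pm)v+O(v^2/k^2))$ stays away from $1$. So these sides contribute $O(\epsilon^3)$, as do the atoms outside $(a_-,a_+)$.

On the horizontal side, both $e^{i\theta}$ and $e^{-\xi^2}$ are $O(\epsilon^2)$ by (14), and $\int|\phi(y-z)|\,|dz|\le\epsilon^{-1}$. Replacing the integrand there by $\phi(y-z)e^{i\theta(z)}$ thus costs $O(\epsilon^3)$. Estimating $\phi*e^{-\xi^2}$ with (14), we find
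$$g(y):=\phi*\nu(y)-1=2\operatorname{Re}E_1(y)+\beta\epsilon^2+O\Big(\epsilon^2\frac{1+|y|}k\Big). \tag{16}$$

(iii) *The second smoothing.* By (15) and (16), $g=O(\epsilon)$ and
$$g(y)^2=4\epsilon^2\cos^2(ky+\text{const})+O\big(\epsilon^2(1+|y|)/k\big).$$
Insert these expressions into (2), and integrate against $\phi(y)$. The range $|y|>3k$ contributes $O(\epsilon^9)$, since $\Psi(\phi*\nu)$ and $E_1$ are bounded on the real line. We have $\int\phi E_1=E_2(0)$, and the mean of $4\cos^2(ky+\text{const})$ under $\phi$ is $2+O(e^{-2k^2})$. Hence
$$\mathcal N\nu(0)=2\operatorname{Re}E_2(0)+(\beta+p-2)\epsilon^2+O(\epsilon^2/k).$$
Now (15) with $T=2$ and $y=0$ gives (13). ∎

### B. The Left End

A barrier must have a first atom, and no zeros may be lost near it. We arrange this by slowing the comb down until its atoms are far apart. Let
$$\mathcal A=\{(a,w)\in(0,\infty)^2:\ \mathcal N\lambda_{a,w}(0)>0>\mathcal N\lambda_{a,w}(a/2)\}.$$
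The *pair* of an atom consists of the distance to the next atom on its right, together with its mass. The *midpoint* of an atom lies halfway to that next atom.

**Lemma 11.** (a) $\mathcal A$ is path connected and contains $(a_*,w_*)$.

(b) Let $\mathcal C\subset\mathcal A$ be compact, and let $C>0$. There are an integer $N\ge1$ and an $\varepsilon>0$ with the following property. Let $\mu$ be a discrete measure giving mass at most $C$ to unit intervals. Suppose that the pairs of an atom and of its $N$ neighbors on each side all lie within $\varepsilon$ of one point of $\mathcal C$. Then $\mathcal N\mu>\varepsilon$ at that atom, and $\mathcal N\mu<-\varepsilon$ at its midpoint.

*Proof.* (a) The periodized Gaussian $\varphi=\phi*\lambda_{a,1}$ is even, and it is strictly decreasing on $[0,a/2]$ by the Jacobi triple product formula. The same holds for $h=\Psi(w\varphi)$. Hence
$$\mathcal N\lambda_{a,w}(0)-\mathcal N\lambda_{a,w}(\tfrac a2)=2\int_0^{a/4}\big[h(y)-h(\tfrac a2-y)\big]\big[\varphi(y)-\varphi(\tfrac a2-y)\big]dy>0.$$
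Both terms on the left are continuous in $(a,w)$ and strictly increasing in $w$. They are negative for small $w$ and positive for large $w$. So $\mathcal A=\{w_-(a)<w<w_+(a)\}$ for continuous functions $w_-<w_+$. It contains $(a_*,w_*)$ by (4).

(b) Otherwise take counterexamples with $N\to\infty$ and $\varepsilon\to0$, translated to put the atom at $0$. A subsequence converges vaguely to some $\lambda_{a,w}$ with $(a,w)\in\mathcal C$. This contradicts Lemma 1(b). ∎

*Proof of Lemma 9.* Choose $\delta\in(0,1)$ so that $c_0+\delta<\pi$ if $c_0<\pi$, and so that every slope of $H$ below $-\pi$ is below $-\pi-\delta$. Put $\beta=3+\cos\delta-p$ and $\delta'=(1-\cos\delta)/3$.

(i) *The frequency.* Let $\Lambda(v)=\ln(1+e^v)$, and let $\xi_0$ be a large constant. With $\ell_0=\xi_0^3$ and $\ell_k=L^{3/4}$ for $k\ge1$, define $\xi$ by
$$\tfrac23\xi(x)^3=\tfrac23\xi_0^3+\sum_{k=0}^mc_k\ell_k\,\Lambda\Big(\frac{x-s_kL}{\ell_k}\Big),\qquad\text{so that}\qquad\sigma(x)=\sum_{k=0}^mc_k\Lambda'\Big(\frac{x-s_kL}{\ell_k}\Big).$$
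Since $0\le\Lambda(v)-v_+\le e^{-|v|}$, we have, uniformly in $x$,
$$\tfrac23\xi(x)^3=L\,H(x/L)+O(L^{3/4}). \tag{17}$$
In both sums, the terms with $k\ge1$ tend to zero uniformly on $x\le s_1L/2$. Also $H$ is bounded away from zero on $[s_1/2,\infty)$. So for large $L$,
$$\xi_0/2\le\xi(x),\qquad\xi(x)^3\le C_H(\xi_0^3+x_+), \tag{18}$$
where $C_H$ depends only on $H$.

The function $\Lambda'(v)=1/(1+e^{-v})$ is holomorphic and bounded by $2$ where $|\operatorname{Im}v|\le1$ or $|\operatorname{Re}v|\ge1$. The $k$th term of $\sigma$ is thus holomorphic and bounded by $2|c_k|$ on the disc of radius $(\ell_k+|x-s_kL|)/3$ about $x$. By (18), this radius exceeds $\xi(x)^2$ for every real $x$ and every $k$, if first $\xi_0$ and then $L$ are large.

So Lemma 10 applies with $M=2\sum|c_k|$. Take any antiderivative $\theta$, and let $\nu$ be the resulting comb. Fix $\xi_0$ so large that the error in (13) is at most $\delta'$, both for $\xi$ and for the constant frequency $\xi_0$. The constant case shows that
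$$(a_0,w_0):=\Big(\frac{2\pi}{\xi_0},\ \frac{2\pi}{\xi_0}\big(1+\beta e^{-\xi_0^2}\big)\Big)\in\mathcal A.$$

(ii) *Attaching the left end.* Let $\mathcal C$ be a path in $\mathcal A$ from $(a_0,w_0)$ to $(a_*,w_*)$. Consider measures made of the restriction of $\nu$ to a right half-line, preceded by atoms whose pairs lie in $\mathcal C$. All of them satisfy the mass conditions of Lemma 1(d), to the right of any of their atoms, with one constant $C$. Let $C'$ be the constant of Lemma 1(d), and let $N,\varepsilon$ be given by Lemma 11(b).

Fix $X$, independent of $L$, so large that the following hold for all large $L$.

- On $(-\infty,-X/4]$ we have $|\sigma|<1$, and the pairs of $\nu$ lie within $\varepsilon/2$ of $(a_0,w_0)$.
- Each of $(-3X/4,-X/2)$ and $(-X/2,-X/4)$ contains at least $N+1$ atoms of $\nu$.
- $C'e^{-(x+X)^2/4}\le\delta'e^{-\xi(x)^2}$ for $x\ge-3X/4$. This is possible by (18).

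Keep the atoms of $\nu$ in $[-X,\infty)$. Continue to the left with atoms whose pairs run along $\mathcal C$ from $(a_0,w_0)$ to $(a_*,w_*)$, in a fixed finite number of steps of size at most $\varepsilon/2N$. After that, continue with the constant pair $(a_*,w_*)$ forever. By Lemma 11(b), the image of this measure under $\mathcal N$ exceeds $\varepsilon$ at every atom left of $-X/2$, and is below $-\varepsilon$ at their midpoints.

Now delete all but the rightmost $N'$ atoms of the constant stretch, and call the result $\hat\mu$. Deletion lowers the image, so all these midpoints remain negative. This includes the one just left of the first remaining atom. The remaining atoms of the constant stretch stay positive by (4). If $N'$ is a large enough constant, Lemma 1(d) shows that the other atoms left of $-X/2$ stay positive too.

Finally compare $\hat\mu$ with $\nu$ by Lemma 1(d), and use (13). With $\vartheta=\theta-\sigma$, we get
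$$\Big|e^{\xi^2}\mathcal N\hat\mu-\big(2\cos\vartheta+1+\cos\delta\big)\Big|\le2\delta'<1-\cos\delta\qquad\text{on }[-3X/4,\infty). \tag{19}$$

(iii) *The zeros.* Number the atoms of $\hat\mu$ from the left. Add a multiple of $2\pi$ to $\theta$ so that $\theta(\hat x_j)=2\pi j$ for the atoms in $[-X,\infty)$. The number of negative atoms is bounded in $L$, and so is their extent. In particular $\theta(0)=O(1)$.

Pick $j_0$ such that $\hat x_{j_0-1}$ and $\hat x_{j_0}$ lie in $(-3X/4,-X/2)$. By (19), on $[-3X/4,\infty)$ the function $\mathcal N\hat\mu$ is negative where $\vartheta\in\pi+2\pi\mathbb Z$. It is positive where $\vartheta$ is at distance at least $\delta$ from that set. For $j\ge j_0$ we can therefore choose zeros with
$$2\pi j-\pi<\vartheta(\hat z_{2j-1})<2\pi j-\pi+\delta,\qquad2\pi j+\pi-\delta<\vartheta(\hat z_{2j})<2\pi j+\pi.$$
For $j<j_0$ choose zeros $\hat z_{2j-1}<\hat x_j<\hat z_{2j}$ between the two adjacent points at which $\mathcal N\hat\mu$ is known to be negative. These points are the midpoints, except that between $\hat x_{j_0-1}$ and $\hat x_{j_0}$ we use $\vartheta^{-1}(2\pi j_0-\pi)$. That point lies between these two atoms because $|\sigma|<1$ there. The zeros chosen are increasing, so we have a barrier.

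For $j<j_0$ we have $t_j=O(1)$ and $t_j<\hat x_j$. For $j\ge j_0$ we have
$$2\pi j-\pi+\sigma(t_j)<\theta(t_j)<2\pi j-\pi+\delta+\sigma(t_j). \tag{20}$$
By (17), $\theta(sL)=2\pi L^{4/3}(\Theta(s)+o(1))$ uniformly for bounded $s\ge0$. Together with (20), this proves (a).

On $x\le(s_1-\eta)L$ we have $\sigma\le c_0+o(1)$. If $c_0<\pi$, then (20) gives $\theta(t_j)<2\pi j$, which is (b). On the range in (c), $\sigma$ converges uniformly to the slope of $H$. There (20) gives $\theta(t_j)<2\pi(j-1)$, which is (c). ∎

## VI. Discussion

The order enters Theorem 1 only through the scaling $B=\sqrt\alpha A$. The reason is visible in (13). The nonlinearity $\Psi$ changes the mean level of the ripple, which a small change of the masses absorbs, but to leading order it does not change the phase.

Several related questions remain.

- We obtain no rate of convergence in Theorem 1. We also describe the mass points only on scales proportional to $A$, and not their individual gaps.
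- The comparison principle rests on total positivity and translation invariance. It is natural to try it on other noise densities, and on the Poisson and binomial channels, where translation invariance would need a substitute.
- Our comparisons are all at a fixed order. Across orders, the monotonicity of $e^{\frac{\alpha-1}{\alpha}C_\alpha}q_\alpha$ proposed in [1, Conjecture 1] does not hold in general; here $C_\alpha$ and $q_\alpha$ are the Rényi capacity and center. Take the erasure family of [1, Example 4] with $n=10^4$ and $\gamma=3/4$, and add a point mass at a new output symbol. By [1, Lemma 21], the measure in question gives that symbol mass $e^{-C_\alpha/\alpha}$. This equals $1/11$ at $\alpha=1$ and $(1+(103/4)^2)^{-1/2}<1/25$ at $\alpha=2$.

## References

[1] B. Nakiboğlu, "The Rényi capacity and center," *IEEE Trans. Inf. Theory*, vol. 65, no. 2, pp. 841–860, 2019; arXiv:1608.02424.

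[2] R. Sibson, "Information radius," *Z. Wahrscheinlichkeitstheorie verw. Gebiete*, vol. 14, pp. 149–160, 1969.

[3] R. G. Gallager, "A simple derivation of the coding theorem and some applications," *IEEE Trans. Inf. Theory*, vol. 11, no. 1, pp. 3–18, 1965.

[4] J. G. Smith, "The information capacity of amplitude- and variance-constrained scalar Gaussian channels," *Information and Control*, vol. 18, pp. 203–219, 1971.

[5] A. Dytso, S. Yagli, H. V. Poor, and S. Shamai, "The capacity achieving distribution for the amplitude constrained additive Gaussian channel: An upper bound on the number of mass points," *IEEE Trans. Inf. Theory*, vol. 66, no. 4, pp. 2006–2022, 2020.

[6] H. Wang, L. Barletta, and A. Dytso, "An improved lower bound on cardinality of support of the amplitude-constrained AWGN channel," arXiv preprint, 2025.

[7] H. H. Mattingly, M. K. Transtrum, M. C. Abbott, and B. B. Machta, "Maximizing the information learned from finite data selects a simple model," *Proc. Natl. Acad. Sci. USA*, vol. 115, no. 8, pp. 1760–1765, 2018.

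[8] M. C. Abbott and B. B. Machta, "A scaling law from discrete to continuous solutions of channel capacity problems in the low-noise limit," *J. Stat. Phys.*, vol. 176, pp. 214–227, 2019.

[9] N. Sharma and S. Shamai, "Transition points in the capacity-achieving distribution for the peak-power limited AWGN and free-space optical intensity channels," *Probl. Inf. Transm.*, vol. 46, no. 4, pp. 283–299, 2010.

[10] S. Karlin, *Total Positivity*, vol. I. Stanford University Press, 1968.

[11] S. Karlin and W. J. Studden, *Tchebycheff Systems: With Applications in Analysis and Statistics*. Interscience, 1966.

[12] H. Berestycki and L. Nirenberg, "On the method of moving planes and the sliding method," *Bol. Soc. Brasil. Mat.*, vol. 22, pp. 1–37, 1991.
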